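\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{construction}[subsection]{Construction}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\rB}{\mathrm{B}}
\newcommand{\rZ}{\mathrm{Z}}
\newcommand{\cdh}{\mathrm{cdh}}
\newcommand{\mot}{\mathrm{mot}}
\newcommand{\syn}{\mathrm{syn}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\dq}{/\!\!/}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
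\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\colim}{colim}

\title[Cdh descent for Cartier smooth algebras]{Cdh Descent via the Normal Cone of the Diagonal \\ and the Motivic Cohomology of Cartier Smooth Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that differential forms satisfy cdh descent on every Cartier smooth $\Fp$-algebra, with no finiteness hypothesis, and that this property characterizes Cartier smoothness among algebras with flat cotangent complex. It follows that the motivic cohomology of Elmanto--Morrow is $\mathbb{A}^1$-invariant on all Cartier smooth schemes, and that such a scheme is $K$-regular if its valuative dimension is finite.
\end{abstract}

\maketitle

\section{Introduction}

Several classes of $\Fp$-algebras serve as substitutes for smooth algebras in $K$-theory and $p$-adic cohomology. The main ones are:
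\begin{enumerate}
\item regular Noetherian rings;
\item perfect rings, and smooth algebras over them; and
\item valuation rings, and smooth algebras over them.
\end{enumerate}
Kelly--Morrow \cite{KM21} isolated what they have in common. An $\Fp$-algebra $A$ has \emph{flat cotangent complex} if $\LL_{A/\Fp}$ is a flat module in degree zero. It is \emph{Cartier smooth} if, in addition, the inverse Cartier operator
\[C^{-1}\colon \Omega^j_A\to H^j(\Omega^\bullet_A)\]
is bijective for all $j\ge 0$.

The three classes also share a property of a different kind: their $K$-theory is homotopy invariant. This is classical for (1), and for (2) and (3) we refer to Antieau--Mathew--Morrow \cite[Theorem 1.5 and Section 2]{AMM22}. Elmanto--Morrow \cite[Theorem 1.4]{EM23} proved the analog of (1) for motivic cohomology; see Bouis--Kundu \cite{BK25} and Bouis \cite{Bou26} for valuation rings and other non-Noetherian examples. Each of these results uses features of the class at hand. To our knowledge, it has been an open problem whether Cartier smoothness alone implies homotopy invariance.

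By the work of Corti\~nas--Haesemeyer--Weibel \cite{CHW08} in characteristic zero and of Elmanto--Morrow in characteristic $p$, one expects this to be a question about the cdh cohomology of differential forms. Our main result answers that question:

\begin{theorem}[Section \ref{sec:descent}]\label{thm:main}
Let $A$ be an $\Fp$-algebra with flat cotangent complex. The following are equivalent:
\begin{enumerate}
\item[(a)] $A$ is Cartier smooth;
\item[(b)] the map $A\to R\Gamma_{\cdh}(\Spec A,\cO)$ is an equivalence; and
\item[(c)] the map $\Omega^j_A\to R\Gamma_{\cdh}(\Spec A,\Omega^j)$ is an equivalence for all $j\ge0$.
\end{enumerate}
\end{theorem}

For smooth varieties, (c) follows from strong forms of resolution of singularities (cf.\ \cite{Gei06}), and its part in degree zero is due to Huber--Kelly \cite{HK18}. We do not use resolution, and the general case cannot be reached from smooth varieties by passing to limits. Indeed, a Cartier smooth algebra need not be normal, as the perfection of a nodal curve shows, and its Frobenius need not be flat \cite{NF26}.

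The structure sheaf can be studied by adjoining $p$-power roots, since perfect rings satisfy (b). This says nothing directly about forms of positive degree, which vanish on perfect rings. The main step is therefore a reduction to the structure sheaf:

\begin{theorem}[Section \ref{sec:cone}]\label{thm:generation}
Let $A$ be an $\Fp$-algebra with flat cotangent complex. The multiplication map
\[\Omega^j_A\otimes_A H^i_{\cdh}(\Spec A,\cO)\to H^i_{\cdh}(\Spec A,\Omega^j)\]
is surjective for all $i,j\ge0$.
\end{theorem}

The proof takes place on the deformation to the normal cone of the diagonal of $A\otimes A$. Modulo any power of the deformation parameter, this ring is a filtered colimit of polynomial algebras over the second copy of $A$. We show that this suffices to control its cdh cohomology along the special fiber. A class coming from the first copy of $A$ is then a combination of classes from the second copy, with differential forms as coefficients. Restricting to the diagonal gives the theorem.

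\subsection{Homotopy invariance}
Let $\ZZ(j)^{\mot}$ be the motivic cohomology of \cite{EM23}, and let $\ZZ(j)^{\mathbb{A}}$ be the $\mathbb{A}^1$-invariant theory of Bachmann--Elmanto--Morrow \cite{BEM25}. Up to shifts, they are the graded pieces of filtrations on $K$ and $KH$, respectively. We call a quasi-compact, quasi-separated $\Fp$-scheme \emph{Cartier smooth} if it is covered by spectra of Cartier smooth rings.

\begin{theorem}[Section \ref{sec:motivic}]\label{thm:motivic}
Let $X$ be a Cartier smooth scheme. The maps
\[\ZZ(j)^{\mot}(X)\to \ZZ(j)^{\mathbb{A}}(X)\qquad\text{and}\qquad \ZZ(j)^{\mot}(X)\to\ZZ(j)^{\mot}(\mathbb{A}^n_X)\]
are equivalences for all $j,n\ge0$.
\end{theorem}

This settles the problem for motivic cohomology. For $K$-theory we obtain:

\begin{theorem}[Section \ref{sec:motivic}]\label{thm:K}
Let $X$ be a Cartier smooth scheme of finite valuative dimension. Then $K(X)\simeq K(\mathbb{A}^n_X)\simeq KH(X)$ for all $n\ge0$.
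\end{theorem}

The hypothesis on the dimension is used only for the convergence of a filtration whose graded pieces vanish. We do not know whether it can be removed. No such hypothesis enters Theorems \ref{thm:main}, \ref{thm:generation}, and \ref{thm:motivic}.

\subsection{Outline}
Section \ref{sec:recollect} collects the results from the literature that we use, together with their first consequences. Section \ref{sec:poly} computes the cdh cohomology of forms on a polynomial ring. We apply this in Section \ref{sec:cone} to prove Theorem \ref{thm:generation}, from which Theorem \ref{thm:main} is deduced in Section \ref{sec:descent}. Theorems \ref{thm:motivic} and \ref{thm:K} are proved in Section \ref{sec:motivic}.

\section{Recollections on cdh sheaves and Cartier smoothness}\label{sec:recollect}

All rings are commutative $\Fp$-algebras. Tensor products and differential forms are taken over $\Fp$ unless a base is indicated. We write $M\dq t$ for the cofiber of multiplication by $t$ on a complex $M$, and $D^{[a,b]}$ for the complexes with cohomology in degrees $[a,b]$. A functor is \emph{finitary} if it commutes with filtered colimits of rings.

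\subsection{Cdh sheafification}\label{subsec:cdh}
Fix a ring $S$, and let $F$ be a finitary functor from $S$-algebras to complexes or spectra. We use the following properties of its cdh sheafification $L_{\cdh}F$, for which we refer to \cite{GK15}, \cite[Section 2]{EHIK21}, and \cite{EM23}.
\begin{enumerate}
\item The functor $L_{\cdh}F$ is finitary and inverts $T\to T_{\rm red}$. The functor $F\mapsto L_{\cdh}F(T)$ commutes with colimits.
\item We have $F(V)\simeq L_{\cdh}F(V)$ for every henselian valuation ring $V$.
\item Suppose that $F$ takes values in $D^{\ge n}$ for a fixed $n$, or that $S=\Fp$. If $F$ vanishes on henselian valuation rings, then $L_{\cdh}F=0$.
\item If $F$ is connective and $T$ has valuative dimension at most $d$, then $L_{\cdh}F(T)$ is $(-d)$-connective.
\end{enumerate}
If $F$ takes values in abelian groups, then $L_{\cdh}F$ is the cdh cohomology of the associated abelian sheaf. We call sheaves of this form \emph{discrete}. A map of discrete sheaves is the same as a map of abelian sheaves, so it is determined by its values on henselian valuation rings. We set
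\[C(F):=\cofib(F\to L_{\cdh}F),\qquad \cH^j:=L_{\cdh}\Omega^j,\qquad C^j:=C(\Omega^j).\]
The sum $\bigoplus_j\cH^j(T)$ is a graded module over $\Omega^*_T$. We extend $C^j$ to schemes by Zariski descent.

\begin{lemma}\label{lem:local}
If all local rings of $T$ are valuation rings, then $C^j(T)=0$. For any ring $S$ and any $f\in S$, we have $C^j(S)[1/f]\simeq C^j(S[1/f])$.
\end{lemma}

\begin{proof}
On the small Nisnevich site of $T$, the functor $C^j$ is a sheaf with values in $D^{\ge-1}$. Its stalks are its values on certain henselian valuation rings, so they vanish. For the second claim, consider the map $\cH^j(T)[1/f]\to\cH^j(T[1/f])$ of cdh sheaves on $S$-algebras $T$. It is an equivalence on valuation rings by the first claim, so \ref{subsec:cdh}(3) applies.
\end{proof}

\begin{lemma}\label{lem:injective}
If $A$ is reduced and $\Omega^1_A$ is flat, then $C^j(A)\in D^{\ge0}$.
\end{lemma}

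\begin{proof}
We must show that a nonzero $\omega\in\Omega^j_A$ has nonzero image in $H^0\cH^j(A)$. Write $\Omega^j_A$ as a filtered colimit of finite free modules $M_\alpha$, with compatible lifts $\omega_\alpha$ of $\omega$. The loci $U_\alpha\subset\Spec A$ on which $\omega_\alpha$ does not vanish form a decreasing family of quasi-compact opens. They are nonempty since $A$ is reduced. Their intersection is therefore nonempty, and so it contains a minimal prime $\mathfrak p$. Then $A_{\mathfrak p}$ is a field, and $\omega$ is nonzero in $\Omega^j_{A_{\mathfrak p}}\simeq\cH^j(A_{\mathfrak p})$.
\end{proof}

\subsection{Cartier smooth rings}\label{subsec:cartier}
Cartier smooth rings are reduced, since $C^{-1}$ is the Frobenius in degree zero. They are stable under localization and, by the K\"unneth formula, under polynomial extensions. By theorems of Gabber--Ramero \cite[Section 6.5]{GR03} and Gabber \cite[Appendix]{KST21}, \emph{every valuation ring $V$ is Cartier smooth}; see \cite[Section 2]{KM21}. In particular, $\Omega^j_V$ is torsion-free.

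Together with \ref{subsec:cdh}(3), this gives a principle that we use repeatedly. If a map $F\to G$ of finitary functors on rings is an equivalence on Cartier smooth rings, then $C(F)(A)\simeq C(G)(A)$ for every Cartier smooth $A$.

Let $\rB^j\subset\rZ^j\subset\Omega^j$ be the functors of exact and closed forms.

\begin{lemma}\label{lem:boundaries}
Let $A$ be Cartier smooth, and suppose that $C^j(A)\in D^{[a,b]}$ for all $j$, where $b=\infty$ is allowed. Then $C(\rB^j)(A)\in D^{[a,b]}$ for all $j$.
\end{lemma}

\begin{proof}
The differential and the Cartier isomorphism give cofiber sequences
\begin{gather}
C(\rZ^j)(A)\to C^j(A)\to C(\rB^{j+1})(A),\label{eq:ZB1}\\
C(\rB^j)(A)\to C(\rZ^j)(A)\to C^j(A).\label{eq:ZB2}
\end{gather}
The upper bound follows by induction on $j$, starting from $\rB^0=0$. For the lower bound, suppose that $C(\rB^j)(A)\in D^{\ge c}$ for all $j$; this holds for $c=-1$. If $c<a$, then \eqref{eq:ZB1} shows that $C(\rZ^j)(A)\in D^{\ge c+1}$ for all $j$. By \eqref{eq:ZB2}, the same holds for $C(\rB^j)(A)$. We repeat this until $c=a$.
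\end{proof}

\subsection{Syntomic cohomology and $K$-theory}\label{subsec:syn}
Consider the two-term complex
\[\sigma^j:=\bigl[\,\Omega^j\xrightarrow{\,1-C^{-1}\,}\Omega^j/\rB^j\,\bigr]\]
in degrees $0$ and $1$. For a functor $F$, put $NF(T):=\fib(F(T[s])\to F(T))$, where $s\mapsto0$. We need three results.
\begin{enumerate}
\item On rings, $\TC/p$ has a natural decreasing filtration $\Fil^j$, $j\ge0$, with graded pieces $\ZZ/p(j)^{\syn}[2j]$. Its terms are left Kan extended from finitely generated polynomial algebras, and $\Fil^j$ is $(j-1)$-connective (\cite{BMS19} and \cite[Theorem 5.1]{AMMN22}).
\item On Cartier smooth rings, there is a natural equivalence $\ZZ/p(j)^{\syn}\simeq\sigma^j[-j]$ (\cite{KM21}, see \cite[Section 5.1]{LM23}). By (1), it extends to a natural map $\ZZ/p(j)^{\syn}\to\sigma^j[-j]$ on all rings.
\item The fiber of the trace map $K\to\TC$ is a cdh sheaf (\cite{KST18}, \cite{LT19}). Moreover, $NK$ vanishes on smooth algebras over valuation rings \cite[Corollary 2.3 and Proposition 2.4]{AMM22}.
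\end{enumerate}

\begin{lemma}\label{lem:NK}
Let $A$ be Cartier smooth of valuative dimension at most $d$. There is a decreasing filtration with
\[\Fil^0=(NK(A)/p)[1],\qquad \gr^j\simeq C(N\sigma^j)(A)[j],\]
in which $\Fil^j$ is $(j-1-d)$-connective.
\end{lemma}

\begin{proof}
By \ref{subsec:syn}(3) and \ref{subsec:cdh}(3), we have $L_{\cdh}NK=0$, and hence
\[(NK/p)[1]\simeq C(NK/p)\simeq C(N{\TC}/p).\]
Apply $C(N(-))(A)$ to the filtration of \ref{subsec:syn}(1). The graded pieces are identified by \ref{subsec:syn}(2) and Section \ref{subsec:cartier}. The connectivity estimate is \ref{subsec:cdh}(4).
\end{proof}

\section{Cdh cohomology of polynomial rings}\label{sec:poly}

The purpose of this section is to prove the following K\"unneth formula:

\begin{proposition}\label{prop:poly}
Let $T$ be a ring and let $P$ be a polynomial algebra on any set of variables. The multiplication map
\[\bigoplus_{a+b=j}\cH^a(T)\otimes\Omega^b_P\to\cH^j(T\otimes P)\]
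is an equivalence. In particular, $C^j(V\otimes P)=0$ for every valuation ring $V$.
\end{proposition}

The essential case is that of one variable over a valuation ring of rank one. We deduce it from $K$-theory by showing that a filtration degenerates for degree reasons. This way of extracting cohomological statements from localizing invariants is taken from the proofs of the projective bundle formula in \cite{EM23} and \cite{BEM25}.

We need three lemmas. The first is a simple form of formal gluing (cf.\ \cite{BM21}), which will be used again in Section \ref{sec:cone}.

\begin{lemma}\label{lem:divisible}
Let $S$ be a ring, let $t\in S$, and let $\mathfrak a\subset\bigcap_n t^nS$ be an ideal. Then $\cH^j(S)\dq t\to\cH^j(S/\mathfrak a)\dq t$ is an equivalence.
\end{lemma}

\begin{proof}
The functors $T\mapsto\cH^j(T)\dq t$ and $T\mapsto\cH^j(T/\mathfrak aT)\dq t$ are finitary cdh sheaves on $S$-algebras with values in $D^{\ge-1}$. It suffices to compare them on a valuation ring $V$. If $t$ is a unit in $V$, both vanish. If $t=0$ in $V$, then $\mathfrak aV=0$.

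Otherwise, $\mathfrak q:=\sqrt{\mathfrak aV}$ is a prime ideal contained in the prime $\bigcap_nt^nV$, so $t\notin\mathfrak q$. We have $\cH^j(V/\mathfrak aV)\simeq\Omega^j_{V/\mathfrak q}$, and both $\Omega^j_V$ and $\Omega^j_{V/\mathfrak q}$ are $t$-torsion-free. The kernel of the surjection $\Omega^*_V\to\Omega^*_{V/\mathfrak q}$ is generated by $\mathfrak q$ and $d\mathfrak q$. It lies in $t\Omega^*_V$ because $\mathfrak q\subset t^2V$, so the surjection is bijective modulo $t$.
\end{proof}

\begin{lemma}\label{lem:amplitude}
If $V$ is a valuation ring of rank one, then $C^j(V[x])\in D^{[0,1]}$.
\end{lemma}

\begin{proof}
The lower bound is Lemma \ref{lem:injective}. Let $L$ be the fraction field of $V$, let $\pi\in V$ be a nonzero non-unit, and put $X=\Spec V[x]$. Let $Y$ run through the cofiltered system of blow-ups of $X$ in finitely generated ideals containing a power of $\pi$. Each $Y$ is flat and of finite type over $V$, hence finitely presented. Write $Y_0$ for its reduced special fiber.

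The local rings of $\mathcal Y=\lim Y$ are valuation rings of $L(x)$. Indeed, write a nonzero element of $L(x)$ as $f/g$, with $f,g\in V[x]$ coprime in $L[x]$. The ideal $(f,g)$ contains a power of $\pi$, and locally on its blow-up either $f/g$ or $g/f$ is regular. The local rings of $\lim Y_0$ are the rings $\cO_{\mathcal Y,y}/\sqrt{(\pi)}$, so they are valuation rings too. Cohomology of uniformly bounded below complexes of sheaves commutes with these limits of spectral spaces. Since $C^j$ is finitary, Lemma \ref{lem:local} gives
\[\colim_YC^j(Y)=0=\colim_YC^j(Y_0).\]

By descent for abstract blow-up squares, $\fib(\cH^j(Y)\to\cH^j(Y_0))$ does not depend on $Y$. Passing to the colimit, we obtain
\[\fib\bigl(\cH^j(X)\to\cH^j(X_0)\bigr)\simeq\colim_YR\Gamma_{\rm Zar}\bigl(Y,\ker(\Omega^j_Y\to\Omega^j_{Y_0})\bigr).\]
The special fiber of $Y$ has the same dimension as its generic fiber, so the projective morphism $Y\to X$ has fibers of dimension at most one. Locally on $X$, the scheme $Y$ is thus covered by two affine opens. As $X$ is affine and the kernel is quasi-coherent, the right-hand side lies in $D^{\le1}$. Finally, $X_0$ is an affine line over a field, so $\cH^j(X_0)$ lies in degree zero by Lemma \ref{lem:local}.
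\end{proof}

The third lemma uses the filtration by degree in $s$, which is a version of the ramification filtration of Kato \cite{Kat89}.

\begin{lemma}\label{lem:Nsigma}
Let $A$ be Cartier smooth, and suppose that $C^j(A)\in D^{[a,b]}$ for all $j$. Then $C(N\sigma^j)(A)\in D^{[a+1,b+1]}$, and $H^aC^j(A)$ injects into $H^{a+1}C(N\sigma^j)(A)$.
\end{lemma}

\begin{proof}
Give $s$ and $ds$ weight one, and let a subscript $n$ denote the part of weight $n$. The operator $C^{-1}$ multiplies weights by $p$. Hence $N\sigma^j(T)$ is the increasing union of the subcomplexes
\[F_m(T)=\Bigl[\,\bigoplus_{0<n\le m/p}(\Omega^j_{T[s]})_n\xrightarrow{\,1-C^{-1}\,}\bigoplus_{0<n\le m}(\Omega^j_{T[s]}/\rB^j_{T[s]})_n\,\Bigr],\qquad m\ge0.\]
The differential of $F_m/F_{m-1}$ is $-C^{-1}$, and its source is zero if $p\nmid m$. If $T$ is Cartier smooth, then so is $T[s]$, and the natural map
\[d\colon (F_m/F_{m-1})(T)\to(\rB^{j+1}_{T[s]})_m[-1]\]
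is an equivalence. For every ring $T$, there are natural isomorphisms
\[(\rB^{j+1}_{T[s]})_m\cong\begin{cases}\Omega^j_T&\text{if }p\nmid m,\\ \rB^{j+1}_T\oplus\rB^j_T&\text{if }p\mid m.\end{cases}\]
Their inverses are $\omega\mapsto d(s^m\omega)$ and $(\omega,\eta)\mapsto s^m\omega+s^{m-1}ds\wedge\eta$, respectively.

By Lemma \ref{lem:boundaries}, each $C(F_m/F_{m-1})(A)$ lies in $D^{[a+1,b+1]}$. The same then holds for $C(N\sigma^j)(A)$ and for $C(N\sigma^j/F_1)(A)$. The injectivity follows, since $C(F_1)(A)\simeq C^j(A)[-1]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:poly}]
By induction and passage to filtered colimits, we may assume that $P=\Fp[x]$. Both sides are finitary cdh sheaves in $T$, so it suffices to show that $C^j(V[x])=0$ for every valuation ring $V$ and every $j$. Intersecting $V$ with the finitely generated subfields of its fraction field, we may assume that $V$ has finite rank. Rank zero is covered by Lemma \ref{lem:local}.

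Suppose that $V$ has rank one, and consider the filtration of Lemma \ref{lem:NK} for $A=V[x]$. By Lemmas \ref{lem:amplitude} and \ref{lem:Nsigma}, the homotopy groups of $\gr^j$ lie in degrees $j-2$ and $j-1$. Since the connectivity of $\Fil^n$ tends to infinity, it follows that $\Fil^{j+1}$ is $(j-1)$-connective. If $\Fil^j=0$, then $\gr^j\simeq\Fil^{j+1}[1]$ is $j$-connective, and so $\gr^j$ and $\Fil^{j+1}$ both vanish. As $\Fil^0=0$ by \ref{subsec:syn}(3), we get $C(N\sigma^j)(A)=0$ for all $j$. Lemma \ref{lem:Nsigma}, applied first with $a=0$ and then with $a=1$, gives $C^j(A)=0$.

In higher rank we argue by induction. Let $\mathfrak p$ be the largest non-maximal prime of $V$, and let $\pi\notin\mathfrak p$ be a non-unit, so that $\mathfrak p=\bigcap_n\pi^nV$. Then $C^j(V[x])[1/\pi]\simeq C^j(V_{\mathfrak p}[x])=0$. Applying Lemma \ref{lem:divisible} to both $V$ and $V[x]$, we also get
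\[C^j(V[x])\dq\pi\simeq C^j((V/\mathfrak p)[x])\dq\pi=0.\]
Hence $C^j(V[x])=0$.
\end{proof}

\section{Differential forms via the normal cone of the diagonal}\label{sec:cone}

We turn to Theorem \ref{thm:generation}. We first show that cdh cohomology classes can be lifted along approximate sections. We then construct such sections for the Rees algebra of the diagonal.

\subsection{Approximate sections}
Call a map $Q\to S$ of $\Fp[t]$-algebras \emph{approximately split} if the following holds: for every finitely generated $\Fp[t]$-algebra $R$, every map $R\to S$, and every $n\ge1$, the composite $R\to S/t^n$ lifts to a map $R\to Q/t^n$. All maps are over $\Fp[t]$, and the lifts need not be compatible as $n$ varies.

The use of ultrapowers in the next proof follows the approach to Artin approximation of Becker--Denef--Lipshitz--van den Dries \cite{BDLD79}.

\begin{lemma}\label{lem:approx}
If $Q\to S$ is approximately split, then
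\[H^i(\cH^j(Q)\dq t^c)\to H^i(\cH^j(S)\dq t^c)\]
is surjective for all $i$ and $j$ and all $c\ge1$.
\end{lemma}

\begin{proof}
The functor $F(T)=H^i(\cH^j(T)\dq t^c)$ on $\Fp[t]$-algebras is finitary. By Lemma \ref{lem:divisible}, it inverts the map $T\to\overline T:=T/\bigcap_nt^nT$. Let $\alpha\in F(S)$. It comes from a class $\alpha_0\in F(R)$ along some $\phi\colon R\to S$ with $R$ finitely generated.

Let $Q^*$ and $S^*$ be the ultrapowers for a non-principal ultrafilter on the positive integers. Choose a lift $R\to Q/t^n$ of $\phi$ for each $n$. Together, these define a ring map $R\to\overline{Q^*}$ whose composite to $\overline{S^*}$ is induced by $\phi$. Hence there is a class $\beta\in F(Q^*)\cong F(\overline{Q^*})$ with the same image as $\alpha$ in $F(S^*)\cong F(\overline{S^*})$.

Since $F$ is finitary, $\beta$ comes from a class $\beta_0\in F(R')$ for a finitely generated subalgebra $R'\subset Q^*$. Moreover, there is a finitely generated subalgebra $R''\subset S^*$, containing the images of $R$ and $R'$, such that $\alpha_0$ and $\beta_0$ agree in $F(R'')$. Represent generators of $R'$ and $R''$ by sequences in $Q$ and $S$. The relations of these algebras, and the compatibility of the maps between them, amount to finitely many equations. These hold simultaneously in some coordinate. That coordinate gives maps $R'\to Q$ and $R''\to S$ which induce the same map $R'\to S$, and for which $R\to R''\to S$ is $\phi$. The image of $\beta_0$ in $F(Q)$ then lifts $\alpha$.
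\end{proof}

\subsection{The Rees algebra of the diagonal}\label{subsec:rees}
For a ring $T$, let $I$ be the kernel of the multiplication $T\otimes T\to T$, and put
\[\cR_T:=\bigoplus_{n\in\ZZ}I^nt^{-n}\subset(T\otimes T)[t^{\pm1}],\]
where $I^n=T\otimes T$ for $n\le0$. This is a finitary functor to $t$-torsion-free $\Fp[t]$-algebras, with $\cR_T/t=\bigoplus_{n\ge0}I^n/I^{n+1}$. There are two natural maps $p_1,p_2\colon T\to\cR_T$, given by $p_1(a)=a\otimes1$ and $p_2(a)=1\otimes a$. We regard $\cR_T$ as a $T[t]$-algebra through $p_2$.

If $T$ has flat cotangent complex, then
\begin{equation}\label{eq:sym}
\cR_T/t\cong\Sym_T(\Omega^1_T).
\end{equation}
This is part of Quillen's theory of quasi-regular ideals \cite{Qui70}. To see it directly, left Kan extend the functor $T\mapsto(T\otimes T)/I^n$ from polynomial algebras. The result has $\pi_0$ equal to $(T\otimes T)/I^n$, and it is filtered by the derived symmetric powers of $\LL_{T/\Fp}$ of degree less than $n$. These are discrete when $\LL_{T/\Fp}$ is flat, which gives \eqref{eq:sym}.

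\begin{proposition}\label{prop:split}
Let $T$ have flat cotangent complex, and let $Q\to\cR_T$ be a surjection from a polynomial $T[t]$-algebra. Then $Q\to\cR_T$ is approximately split.
\end{proposition}

Call an algebra \emph{ind-polynomial} if it is a filtered colimit of finitely generated polynomial algebras. Equivalently, every map to it from a finitely presented algebra factors through a polynomial algebra. The proposition rests on the fact that this property is stable under flat deformations:

\begin{lemma}\label{lem:deform}
Let $J$ be a square-zero ideal in a ring $D$, and let $E$ be a flat $D$-algebra. If $\overline E=E/JE$ is ind-polynomial over $\overline D=D/J$, then $E$ is ind-polynomial over $D$.
\end{lemma}

\begin{proof}
The letters $x,y,z$ denote finite sets of variables. Suppose given a map $D[x]\to E$ and a factorization $\overline D[x]\xrightarrow{\bar u}\overline D[y]\to\overline E$ of its reduction. We claim that, after adding variables to $y$, it lifts to a factorization $D[x]\xrightarrow{u}D[y]\to E$. Lift $\bar u$ and the images of $y$ arbitrarily. The error on a variable $x_i$ has the form $\sum_lc_le_l$ with $c_l\in J$ and $e_l\in E$. We remove it by adjoining new variables $y'_l\mapsto e_l$ and adding $\sum_lc_ly'_l$ to $u(x_i)$. This does not change $u$ modulo $J$.

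Now consider a map $D[x]/(f_1,\dots,f_m)\to E$. Its reduction factors through a polynomial algebra, so the claim gives a factorization $D[x]\xrightarrow{u}D[y]\to E$ with
\[u(f_i)\in J[y]=J\otimes_{\overline D}\overline D[y].\]
These elements vanish in $JE$, which equals $J\otimes_{\overline D}\overline E$ by flatness. As $\overline E$ is ind-polynomial, they already vanish in $J\otimes_{\overline D}\overline D[z]$ for some factorization $\overline D[y]\xrightarrow{\bar v}\overline D[z]\to\overline E$. Lift $\bar v$ to $v$ using the claim. The restriction of $v$ to $J[y]$ depends only on $\bar v$, so $vu(f_i)=0$ for all $i$. Thus our map factors through $D[z]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:split}]
By \eqref{eq:sym} and Lazard's theorem, $\cR_T/t$ is ind-polynomial over $T$, and in particular flat. Since $\cR_T$ is $t$-torsion-free, we have
\[(\cR_T/t^n)\otimes^{\LL}_{T[t]/t^n}T\simeq\cR_T/t,\]
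so $\cR_T/t^n$ is flat over $T[t]/t^n$. It is then ind-polynomial, by Lemma \ref{lem:deform} and induction on $n$. If $R$ is finitely generated over $\Fp[t]$, any map $R\to\cR_T/t^n$ therefore factors through a polynomial $T[t]/t^n$-algebra. The latter lifts along the surjection $Q/t^n\to\cR_T/t^n$.
\end{proof}

\subsection{Restriction to the diagonal}
Fix $j\ge0$. The multiplication of $T$ induces a ring map $\cR_T\to T[t]$. Along it, there is an $\Fp[t]$-linear derivation
\[\cR_T\to\Omega^1_T[t],\]
obtained by restricting the derivation $(a\otimes b)t^m\mapsto b\,da\cdot t^{m+1}$ of $(T\otimes T)[t^{\pm1}]$. No negative powers of $t$ occur, because the map $a\otimes b\mapsto b\,da$ kills $I^2$. We obtain a map $\Omega^*_{\cR_T}\to\Omega^*_T[t]$ of graded $\Fp[t]$-algebras. Let
\[\lambda\colon\Omega^j_{\cR_T}\to\Omega^j_T\]
be its coefficient of $t^j$ in degree $j$. This map is natural in $T$ and kills $t^{j+1}\Omega^j_{\cR_T}$. For forms of total degree $j$, it satisfies
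\begin{equation}\label{eq:lambda}
\lambda(p_1^*\omega)=\omega,\qquad
\lambda(p_2^*\omega\wedge\eta)=\begin{cases}\omega\cdot\lambda(\eta)&\text{if }\deg\omega=0,\\0&\text{if }\deg\omega>0.\end{cases}
\end{equation}
We want to extend $\lambda$ to cdh cohomology. To do so, we study the finitary functor
\[G(T):=\cH^j(\cR_T)\dq t^{j+1},\]
which takes values in $D^{\ge-1}$.

\begin{lemma}\label{lem:stalk}
Let $V$ be a valuation ring. Then $G(V)$ is concentrated in degree zero, the map $\Omega^j_{\cR_V}\to H^0G(V)$ is surjective, and $\lambda$ vanishes on its kernel.
\end{lemma}

\begin{proof}
Choose a surjection $Q\to\cR_V$ from a polynomial $V[t]$-algebra. By Proposition \ref{prop:poly}, the complex $\cH^j(Q)\dq t^{j+1}$ is the module $\Omega^j_Q/t^{j+1}$ in degree zero. Since $V$ has flat cotangent complex, the first two claims follow from Proposition \ref{prop:split} and Lemma \ref{lem:approx}.

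For the last claim, let $L$ be the fraction field of $V$. As $\Omega^j_V$ injects into $\Omega^j_L$, it suffices to show that
\begin{equation}\label{eq:inj}
\Omega^j_{\cR_T}/t^{j+1}\to H^0G(T)
\end{equation}
is injective for $T=L$. The field $L$ is the filtered union of its smooth $\Fp$-subalgebras, so we may instead take $T$ to be a smooth domain. Then $\cR_T$ is smooth, and $t$ generates a prime ideal by \eqref{eq:sym}. The localization $W$ of $\cR_T$ at this prime is a discrete valuation ring. Since $\Omega^j_{\cR_T}$ is projective, the map
\[\Omega^j_{\cR_T}/t^{j+1}\to\Omega^j_W/t^{j+1}=H^0(\cH^j(W)\dq t^{j+1})\]
is injective. It factors through \eqref{eq:inj}.
\end{proof}

\begin{construction}
By Lemma \ref{lem:stalk} and \ref{subsec:cdh}(3), the sheaf $L_{\cdh}G$ is discrete. The corresponding abelian sheaf is a quotient of the sheaf associated to $T\mapsto\Omega^j_{\cR_T}$, and the sheafification of $\lambda$ factors through this quotient. We thus obtain a natural transformation
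\[\Lambda\colon G\to L_{\cdh}G\to\cH^j,\]
which on valuation rings is the map induced by $\lambda$.
\end{construction}

\begin{proof}[Proof of Theorem \ref{thm:generation}]
The composite
\[\cH^j\xrightarrow{p_1^*}G\xrightarrow{\Lambda}\cH^j\]
is an endomorphism of a discrete sheaf. By \eqref{eq:lambda}, it is the identity on valuation rings, so it is the identity. In particular, $\Lambda\colon H^iG(A)\to H^i\cH^j(A)$ is surjective.

Choose a polynomial $\Fp[t]$-algebra $P$ and a surjection $\rho\colon P\to\cR_A$. For every $A$-algebra $T$, the maps $p_2$ and $\rho$ define a natural map $q_T\colon T\otimes P\to\cR_T$. The map $q_A$ is approximately split by Proposition \ref{prop:split}. By Proposition \ref{prop:poly}, multiplication by $t$ is injective on the cohomology of $\cH^j(A\otimes P)$, so that $H^i\cH^j(A\otimes P)$ surjects onto $H^i(\cH^j(A\otimes P)\dq t^{j+1})$. Lemma \ref{lem:approx} now shows that
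\[\Lambda q_A^*\colon H^i\cH^j(A\otimes P)\to H^i\cH^j(A)\]
is surjective.

It remains to compute this map. By Proposition \ref{prop:poly}, the functor $T\mapsto\cH^j(T\otimes P)$ is a discrete cdh sheaf on $A$-algebras. Compare $\Lambda q_T^*$ with the composite
\[\bigoplus_{a+b=j}\cH^a(T)\otimes\Omega^b_P\to\cH^0(T)\otimes\Omega^j_P\xrightarrow{1\otimes\lambda\rho^*}\cH^0(T)\otimes\Omega^j_A\to\cH^j(T),\]
in which the first map is the projection and the last is multiplication. By \eqref{eq:lambda}, these two maps of discrete sheaves agree on valuation rings. Hence they agree. Taking $T=A$, we conclude that $H^i\cH^j(A)=\Omega^j_A\cdot H^i\cH^0(A)$.
\end{proof}

\section{Cdh descent for Cartier smooth algebras}\label{sec:descent}

We combine Theorem \ref{thm:generation} with passage to the perfection.

\subsection{The perfected structure sheaf}
Let $\varphi$ be the Frobenius of $\cO$, and put $\cO_{\perf}=\colim_\varphi\cO$. By a theorem of Gabber, the functor $X\mapsto R\Gamma_{\rm Zar}(X,\cO_{\perf})$ satisfies descent for the h-topology, and in particular for the cdh topology; see \cite[Theorem 3.3]{BST17} and \cite[Theorem 4.1]{BS17}. For every ring $A$ we therefore have
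\begin{equation}\label{eq:perf}
\colim_\varphi C^0(A)\simeq C(\cO_{\perf})(A)=0.
\end{equation}

\begin{lemma}\label{lem:lowest}
Let $A$ be Cartier smooth. If $C^j(A)\in D^{\ge a}$ for all $j$, then $H^aC^0(A)=0$.
\end{lemma}

\begin{proof}
The sequence $0\to\cO\xrightarrow{\varphi}\cO\xrightarrow{d}\rB^1\to0$ is exact on Cartier smooth rings, so there is a cofiber sequence
\[C^0(A)\xrightarrow{\varphi}C^0(A)\to C(\rB^1)(A).\]
The last term lies in $D^{\ge a}$ by Lemma \ref{lem:boundaries}. Hence $\varphi$ is injective on $H^aC^0(A)$. By \eqref{eq:perf}, every class in this group is killed by a power of $\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $a>0$ we have $H^aC^j(A)=H^a\cH^j(A)$, while $H^0C^j(A)$ is the cokernel of $\Omega^j_A\to H^0\cH^j(A)$. Theorem \ref{thm:generation} therefore gives, for each $a\ge0$, the implication
\begin{equation}\label{eq:implication}
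H^aC^0(A)=0\quad\Longrightarrow\quad H^aC^j(A)=0\text{ for all }j.
\end{equation}

Assume (a). By Lemma \ref{lem:injective}, all $C^j(A)$ lie in $D^{\ge0}$. If they all lie in $D^{\ge a}$, then Lemma \ref{lem:lowest} and \eqref{eq:implication} show that they all lie in $D^{\ge a+1}$. So they vanish, which is (c).

Clearly (c) implies (b). If (b) holds, then $A$ is reduced by \ref{subsec:cdh}(1), and (c) follows from Lemma \ref{lem:injective} and \eqref{eq:implication}.

Finally, assume (c). The Hodge spectral sequence shows that $\Omega^\bullet_A\simeq R\Gamma_{\cdh}(\Spec A,\Omega^\bullet)$. Since valuation rings are Cartier smooth, $C^{-1}$ identifies the cdh sheaves associated to $\Omega^j$ and $\rZ^j/\rB^j$. The cohomology sheaves of $\Omega^\bullet$ thus have no higher cohomology on $\Spec A$, and the edge map
\[H^j(\Omega^\bullet_A)\to H^0_{\cdh}(\Spec A,\rZ^j/\rB^j)\cong H^0_{\cdh}(\Spec A,\Omega^j)=\Omega^j_A\]
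is an isomorphism. By naturality it is left inverse to $C^{-1}$, which proves (a).
\end{proof}

\section{Homotopy invariance of motivic cohomology and $K$-theory}\label{sec:motivic}

It remains to deduce Theorems \ref{thm:motivic} and \ref{thm:K}. Both follow from the next consequence of Theorem \ref{thm:main}:

\begin{proposition}\label{prop:syn}
If $A$ is Cartier smooth, then $C(\ZZ/p(j)^{\syn})(A)$ and $C(N\sigma^j)(A)$ vanish for all $j\ge0$.
\end{proposition}

\begin{proof}
All $C^j(A)$ vanish by Theorem \ref{thm:main}, so all $C(\rB^j)(A)$ vanish by Lemma \ref{lem:boundaries}. Hence $C(\sigma^j)(A)=0$, and the first claim follows from \ref{subsec:syn}(2) and Section \ref{subsec:cartier}. The second follows from Lemma \ref{lem:Nsigma}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:motivic}]
By Zariski descent, we may assume that $X=\Spec A$ with $A$ Cartier smooth. Let $M$ be the cofiber of $\ZZ(j)^{\mot}(X)\to\ZZ(j)^{\mathbb{A}}(X)$. Elmanto--Morrow prove that $M[1/p]=0$, and that $M$ is equivalent to the cofiber of
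\[\ZZ_p(j)^{\syn}(X)\to L_{\cdh}\ZZ_p(j)^{\syn}(X),\]
see \cite[Theorems 1.4(3) and 1.6]{EM23}. Thus $M\dq p=0$ by Proposition \ref{prop:syn}, and so $M=0$. The second assertion follows, since $\mathbb{A}^n_X$ is Cartier smooth and $\ZZ(j)^{\mathbb{A}}$ is $\mathbb{A}^1$-invariant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:K}]
We may again assume that $X=\Spec A$. The graded pieces of the filtration of Lemma \ref{lem:NK} vanish by Proposition \ref{prop:syn}, and the connectivity of its terms tends to infinity. Hence $NK(A)/p=0$. By Weibel \cite{Wei81}, the groups $NK_*(A)$ of an $\Fp$-algebra are $p$-power torsion, so $NK(A)=0$. The polynomial rings $A[s_1,\dots,s_n]$ satisfy the same hypotheses as $A$. It follows that $K(A)\simeq K(A[s_1,\dots,s_n])$ for all $n$, and therefore that $K(A)\simeq KH(A)$.
\end{proof}

\end{document}
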